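\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\mathrm e}
\newcommand{\vep}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{Harmonic measure and optimal convergence rates\\ for power-law data}
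\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how fast the exponent $\alpha$ of a regularly varying distribution can be estimated from $n$ observations, in terms of the analytic continuation of the moment function $M(s)=\E[X^s]$. When $M$ continues meromorphically past $\alpha$, the optimal error is $n^{-\omega/2+o(1)}$. Here $\omega$ is the probability that a planar Brownian motion started at $\alpha$ reaches the line $\re s=\alpha/2$ before leaving the domain of $M$. The classical Hall--Welsh rate is the case of a half-plane, and it can be improved by a power of $n$ unless the edge of that half-plane is a natural boundary. When $\alpha$ is a branch point, as is typical of logarithmic slowly varying functions, the optimal error is $(\log n)^{-\Theta/\pi+o(1)}$, where $\Theta$ is the angle through which $M$ continues around $\alpha$. In the standard ``Hill horror'' examples, this is smaller than every power of $1/\log n$.

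One minimum-distance estimator attains all these rates without knowledge of $\omega$ or $\Theta$, and is strongly consistent for every regularly varying distribution, continuous or not. The proof first shows that the fitted distribution inherits the analytic properties of the true one, and then carries the sampling error to the singularity by harmonic measure. We prove matching lower bounds for all estimators and construct confidence intervals.
\end{abstract}

\noindent\emph{MSC:} Primary 62G32, 62G20; secondary 62C20, 30C85.\\
\emph{Keywords:} Regular variation, minimum-distance estimator, rate of convergence, Mellin transform, harmonic measure.

\section{Introduction and motivation}

The PLFit method of Clauset et al.\ \cite{CSN} estimates a power-law exponent by applying Hill's estimator \cite{Hill} above the threshold with the best Kolmogorov--Smirnov fit. Bhattacharya et al.\ \cite{BCHZ} proved its consistency under regular variation and two continuity assumptions, and asked about bias, confidence intervals and the use of other distances. Behind these lies the question that van der Hoorn et al.\ \cite{HVHK} identify as a main obstacle in the analysis of degree distributions: how quickly does an estimate approach the true exponent? We determine the best speed that any estimator can achieve for two broad families of tails, and construct a minimum-distance estimator that achieves it.

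Let $X_1,\dots,X_n$ be independent with distribution function $F$, whose tail $\ov F=1-F$ satisfies
\begin{equation}\label{RV}
\ov F(x)=x^{-\alpha}L(x),
\end{equation}
with $\alpha>0$ and $L$ slowly varying. After replacing $X_i$ by $\max(X_i,1)$, we may take all distributions to live on $[1,\infty)$. Atoms are allowed.

The existing theory measures the difficulty of the problem by the size of the deviation of $L$ from a constant. If
\begin{equation}\label{Hall}
\ov F(x)=cx^{-\alpha}+O(x^{-\alpha(1+\beta)}),
\end{equation}
then Hill's estimator with a suitable threshold has error $O_\prob(n^{-\beta/(2\beta+1)})$ \cite{Hall}, and no estimator does uniformly better \cite{HW,Drees}. Adaptive thresholds come close to this rate when $\beta$ is unknown \cite{CK,BT,LST}, and reduced-bias estimators remove the leading correction term under a further expansion \cite{FH,CGP}. For PLFit itself, Drees et al.\ \cite{DJRW} treat exact Pareto tails, and Wang \cite{Wang} finds an error of order $n^{-1/(\alpha+2)}$ in preferential attachment networks. When $L$ is a power of $\log x$, the bias of Hill's estimator is at least of order $1/\log n$, which produces the Hill horror plots of \cite{Resnick}.

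We measure the difficulty by the analytic structure of the deviation instead. For a distribution function $G$, put
\[
M_G(s)=\int x^s\,dG(x),\qquad \alpha(G)=\sup\{s\in\mathbb R\colon M_G(s)<\infty\}.
\]
Then $M_G$ is holomorphic for $\re s<\alpha(G)$, and $\alpha(F)=\alpha$ under \eqref{RV}. By Landau's theorem \cite[Chapter II]{Widder}, the Laplace transform of a positive measure is singular at its abscissa of convergence. Estimating $\alpha$ therefore means locating the first singularity of $M_F$. Our first definition applies when this singularity is a pole.

\begin{defn}[Harmonic exponent]\label{def-omega}
A domain $\Omega\subseteq\C$ is \emph{admissible} for $F$ when it is symmetric about the real axis, contains $\{\re s<\alpha\}\cup\{\alpha\}$, and $M_F$ extends to a meromorphic function on $\Omega$. Let $\omega(\Omega,\alpha)$ be the probability that a planar Brownian motion started at $\alpha$ reaches $\{\re s=\alpha/2\}$ before leaving $\Omega$. We define $\omega(F)$ as the supremum of $\omega(\Omega,\alpha)$ over admissible $\Omega$, and as $0$ if there is none.
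\end{defn}

The second definition also covers branch points. Let $\Sigma(\Theta,r)=\{0<|z|<r,\ |\arg z|<\Theta/2\}$, regarded as a subset of the Riemann surface of the logarithm, so that $\Theta$ may exceed $2\pi$.

\begin{defn}[Aperture]\label{def-Theta}
Suppose that, for some $K$,
\begin{equation}\label{logbounds}
K^{-1}(1+y)^{-K}\le \e^{\alpha(F)y}\,\ov F(\e^y)\le K(1+y)^K\qquad(y\ge0).
\end{equation}
The \emph{aperture} $\Theta(F)\in[\pi,\infty]$ is the supremum of those $\Theta$ for which, for some $K$, the function $z\mapsto M_F(\alpha-z)$ continues holomorphically to $\Sigma(\Theta,1/K)$ and is bounded there by $K|z|^{-K}$. If \eqref{logbounds} fails for every $K$, we set $\Theta(F)=0$.
\end{defn}

Our main result concerns one estimator $\widehat\alpha_n$, defined in Section \ref{sec-est}, which uses no information about $F$.

\begin{thm}[Convergence rates]\label{thm-upper}
For every $F$ satisfying \eqref{RV}, almost surely,
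\begin{enumerate}
\item[(a)] $\widehat\alpha_n\to\alpha$;
\item[(b)] $|\widehat\alpha_n-\alpha|=O(n^{-\gamma/2})$ for every $\gamma<\omega(F)$;
\item[(c)] $|\widehat\alpha_n-\alpha|=O((\log n)^{-\kappa})$ for every $\kappa<\Theta(F)/\pi$.
\end{enumerate}
\end{thm}

Neither exponent can be improved, even when the domain or the angle is known and the estimator is judged at one fixed distribution at a time.

\begin{thm}[Optimality of the rates]\label{thm-lower}
Let $(\widetilde\alpha_n)$ be any sequence of estimators.
\begin{enumerate}
\item[(a)] Let $\Omega$ be a symmetric domain containing $\{\re s<\sigma'\}$ for some $\sigma'>0$, and let $b_n=n^{o(1)}$. There is an $F$ with $\ov F(x)\sim cx^{-\alpha}$ and $\alpha<\sigma'$, for which $\Omega$ is admissible, $\omega(F)=\omega(\Omega,\alpha)$, and
\[
\liminf_{n\to\infty}\prob_F\big(|\widetilde\alpha_n-\alpha|\le b_nn^{-\omega(F)/2}\big)=0.
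\]
\item[(b)] Let $\pi<\Theta<\infty$ and $0<b_n\to0$. There is an $F$ with $\ov F(x)\sim cx^{-\alpha}$, $\Theta(F)=\Theta$, and
\[
\liminf_{n\to\infty}\prob_F\big(|\widetilde\alpha_n-\alpha|\le b_n(\log n)^{-\Theta/\pi}\big)=0.
\]
\end{enumerate}
In both cases, such $F$ are generic in the Baire spaces defined in Section \ref{sec-lower}.
\end{thm}

Under \eqref{Hall}, the half-plane $\{\re s<\alpha(1+\beta)\}$ is admissible, and for it $\omega(\Omega,\alpha)=2\beta/(2\beta+1)$. The Hall--Welsh exponent is thus half of a gambler's ruin probability. Any continuation beyond this half-plane gives a strictly faster rate. For the Student, Fr\'echet, Burr and Yule--Simon laws, $\omega(F)=1$. For $L(x)=(\log x)^\vartheta$ and for all log-gamma laws, $\Theta(F)=\infty$. Section \ref{sec-ex} gives details.

Several of our ingredients have a history. The abscissa of convergence of a Laplace transform was treated as a statistical parameter in \cite{HTV}. Harmonic measure governs the stability of analytic continuation \cite{Trefethen}, and the gain from continuing on a Riemann surface is studied in \cite{CD}. Complex-analytic bounds of this kind determine minimax rates in other statistical problems \cite{PW,Lu}. The passage from a modulus of continuity to a rate follows Donoho and Liu \cite{DL}, and our use of countably many closed classes is in the spirit of Dembo and Peres \cite{DP}.

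The rest of the paper is arranged as follows. Section \ref{sec-further} defines the estimator, reduces Theorem \ref{thm-upper} to three propositions, and gives examples and further results. Section \ref{sec-stab} proves the two central stability estimates, and Section \ref{sec-lower} proves Theorem \ref{thm-lower}. Auxiliary results are proved in the appendices.

\section{Further results and strategy of proof}\label{sec-further}

Empirical moments estimate $M_F(s)$ at rate $n^{-1/2}$ for $\re s<\alpha/2$, where they have finite variance. If two moment functions are this close there, then at another point $s$ they differ by roughly $n^{-u(s)/2}$ at most, where $u(s)$ is the harmonic measure of that half-plane. At a pole, $u(\alpha)=\omega$. Near the vertex of a sector, $u(\alpha-r)$ is of order $r^{\pi/\Theta}$, and the bound is informative down to $r\approx(\log n)^{-\Theta/\pi}$. To turn this reasoning into a proof, we need a fitted distribution whose moment function continues as far as $M_F$ does.

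\subsection{The minimum-distance estimator}\label{sec-est}

It is convenient to work with
\[
T_G(s)=\int_0^\infty \e^{sy}\,\ov G(\e^y)\,dy=\frac{M_G(s)-1}{s},
\]
which has the same continuation properties as $M_G$. Following the suggestion in \cite{BCHZ} to give the tail more weight, we use a distance of Anderson--Darling type,
\[
d(G,G')^2=\int_0^\infty\Big(\sqrt{\ov G(\e^y)}-\sqrt{\ov{G'}(\e^y)}\Big)^2\frac{dy}{(1+y)^2}.
\]
This is a separable metric bounded by $1$. We use three kinds of classes. Their parameters $a,b,\Theta$ are positive rationals, $K,q\ge1$ and $m\ge0$ are integers, and $V$ is a connected finite union of open discs with rational centres and radii that meets $\{\re s<a\}$.
\begin{itemize}
\item $\mathcal R(a,b,K)$ consists of all $G$ with $K^{-1}x^{-b}\le\ov G(x)\le Kx^{-a}$ for $x\ge1$.
\item $\cM(V,a,K,m,q)$ consists of all $G$ with $\ov G(x)\le Kx^{-a}$ for $x\geq 1$, for which there is a polynomial
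\[
P(s)=(s-p)^q\prod_{i=1}^m(s-z_i),\qquad p\in[-K,K],\quad |z_i|\le K,
\]
such that $PT_G$ extends from $V\cap\{\re s<a\}$ to a holomorphic function on $V$ bounded by $K$.
\item $\cS(\Theta,K)$ consists of all $G$ with $\alpha(G)\in[2/K,K]$ that satisfy \eqref{logbounds}, and for which $T_G(\alpha(G)-z)$ continues holomorphically to $\Sigma(\Theta,1/K)$ with bound $K|z|^{-K}$.
\end{itemize}
List these countably many classes in any fixed order as $\cC_1,\cC_2,\dots$. Let $F_n$ be the empirical distribution function and $\vep_n=2\sqrt{\log n/n}$. Starting from $\cB_0=\{G\colon d(F_n,G)<\vep_n\}$, define, for $1\le j\le n$,
\[
\cB_j=\begin{cases}\cB_{j-1}\cap\cC_j&\text{if this set is non-empty,}\\ \cB_{j-1}&\text{otherwise.}\end{cases}
\]
Thus a constraint is kept whenever the minimum distance to the data stays below the noise level. Choose $\widehat F_n\in\cB_n$, and set
\[
\widehat\alpha_n=\alpha(\widehat F_n).
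\]
For measurability, fix a dense sequence in each finite intersection of listed classes and in the whole space. From the sequence belonging to the kept classes, take the first member in $\cB_0$.

\begin{propn}[The fit inherits the regularity of $F$]\label{prop-inherit}
For every $F$ and $n\ge2$,
\begin{equation}\label{conc}
\prob_F(d(F_n,F)\ge\vep_n)\le3n^{-2}.
\end{equation}
Almost surely, $d(\widehat F_n,F)<2\vep_n$ for all large $n$, and each listed class that contains $F$ contains $\widehat F_n$ for all large $n$.
\end{propn}

The proof is given in Appendix \ref{app-inherit}.

\subsection{Stability of the exponent}

The next two propositions are the core of the argument. They are proved in Section \ref{sec-stab}.

\begin{propn}[Stability at a pole]\label{prop-pole}
Let $0<\gamma<\omega(F)$. There are listed classes $\cM,\cM'$ containing $F$, and constants $C,d_0>0$, such that all $G,G'$ in $\cK=\{G\in\cM\cap\cM'\colon d(F,G)\le d_0\}$ satisfy
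\[
|\alpha(G)-\alpha(G')|\le C\,d(G,G')^\gamma .
\]
\end{propn}

\begin{propn}[Stability at a branch point]\label{prop-branch}
Let $\Theta>\pi/2$, $0<\kappa<\Theta/\pi$ and $\cK=\cS(\Theta,K)$. There is a $d_0>0$ such that all $G,G'\in\cK$ with $0<d(G,G')\le d_0$ satisfy
\[
|\alpha(G)-\alpha(G')|\le|\log d(G,G')|^{-\kappa}.
\]
\end{propn}

Together with \eqref{conc} and the triangle inequality, they give confidence intervals that account for bias.

\begin{cor}[Confidence intervals]\label{cor-CI}
With $\cK$ as in either proposition, let $I_n$ be the closed convex hull of $\{\alpha(G)\colon G\in\cK\cap\cB_0\}$. Then $\prob_G(\alpha(G)\in I_n)\ge1-3n^{-2}$ for all $G\in\cK$ and $n\ge2$. Uniformly over the data, the length of $I_n$ is $O(\vep_n^\gamma)$ in the first case and $O((\log n)^{-\kappa})$ in the second.
\end{cor}

\subsection{Convergence rates: proof of Theorem \ref{thm-upper}}

Work on the almost sure event of Proposition \ref{prop-inherit}. For rational $0<a<\alpha<b$, regular variation gives $F\in\mathcal R(a,b,K)$ for some $K$. Hence $\widehat\alpha_n\in[a,b]$ for large $n$, which proves (a).

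For (b), apply Proposition \ref{prop-pole} with some $\gamma'\in(\gamma,\omega(F))$. For large $n$ we have $\widehat F_n\in\cK$, so that $|\widehat\alpha_n-\alpha|\le C(2\vep_n)^{\gamma'}=O(n^{-\gamma/2})$.

For (c), choose a rational $\Theta$ with $\max(\pi/2,\pi\kappa)<\Theta<\Theta(F)$. Then $F\in\cS(\Theta,K)$ for some $K$, and $\widehat F_n$ lies in the same class for large $n$. Proposition \ref{prop-branch} gives $|\widehat\alpha_n-\alpha|\le|\log(2\vep_n)|^{-\kappa}$. \qed

\subsection{Examples}\label{sec-ex}

\begin{example}[Beyond the Hall--Welsh rate]
Under \eqref{Hall}, $T_F(s)-c/(\alpha-s)$ is holomorphic for $\re s<\alpha(1+\beta)$, so $\omega(F)\ge2\beta/(2\beta+1)$. Suppose that $M_F$ continues across even one point of the line $\re s=\alpha(1+\beta)$. Adding a small disc around that point, and its mirror image, strictly increases the hitting probability. So $\widehat\alpha_n$ beats the Hall--Welsh rate by a power of $n$.
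\end{example}

\begin{example}[Tails with an asymptotic expansion]\label{ex-mero}
Suppose that, for every $b$, the tail $\ov F(x)$ equals a finite sum of terms $cx^{-t}(\log x)^j$ plus $O(x^{-b})$, with $c,t\in\C$ and integers $j\ge0$. Each term has a rational transform, so $M_F$ is meromorphic in $\C$ and $\omega(F)=1$. This includes the Student, Fr\'echet and Burr laws. For Student's law with four degrees of freedom, the error is $n^{-1/2+o(1)}$, against $n^{-1/4}$ for Hill's estimator.

The conclusion also holds for integer-valued data when $\prob(X=k)$ has such an expansion, since each term then contributes a shifted derivative of the zeta function. By Stirling's series, this includes the laws $p_k\propto\Gamma(k+\delta)/\Gamma(k+\delta+\alpha+1)$ arising from preferential attachment.
\end{example}

\begin{example}[Mixtures of power laws]
Let $\ov F(x)=\int_{[\alpha,\infty)}x^{-t}\mu(dt)$ for a probability measure $\mu$, so that $T_F(s)=\int(t-s)^{-1}\mu(dt)$. If $\mu$ has an atom at $\alpha$ and no mass in $(\alpha,\alpha(1+\beta))$, then $\C\setminus[\alpha(1+\beta),\infty)$ is admissible. The hitting probability from $s$ is $\frac2\pi\re\arccos\frac{2s-\alpha}{\alpha(1+2\beta)}$, as one checks from its boundary values. Hence
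\[
\omega(F)\ge\frac2\pi\arccos\frac1{1+2\beta}.
\]
If we only know that $\mu([\alpha,\alpha+u])\ge u^K$ for small $u$, then \eqref{logbounds} holds and $\Theta(F)\ge2\pi$. The error is then at most $(\log n)^{-2+o(1)}$.
\end{example}

\begin{example}[Hill horror distributions]\label{ex-horror}
Suppose that $F$ satisfies \eqref{logbounds} and
\[
\ov F(x)=x^{-\alpha}\ell(\log x)+O(x^{-\alpha-\eta})
\]
for some $\eta>0$, where $\ell$ is holomorphic and of polynomial growth in $\{|y|\ge y_0,\ |\arg y|<\theta\}$. Up to a function holomorphic at $z=0$, $T_F(\alpha-z)$ equals $\int_{y_0}^\infty\ell(y)\e^{-zy}dy$. Deform the path into a circular arc followed by the ray $\arg y=\varphi$, where $|\varphi|<\theta$. This continues the integral to $|\arg z+\varphi|<\pi/2$, with a polynomial bound in $1/|z|$ near $0$ on smaller sectors. Hence $\Theta(F)\ge\pi+2\theta$.

For $L(x)=c(\log x)^{\vartheta}(\log\log x)^{\vartheta'}$ with real $\vartheta,\vartheta'$, every $\theta$ is allowed, so the error is smaller than every power of $1/\log n$. The remainder term allows such data to be rounded to integers. Log-gamma laws, for which $M_F(s)=(1-s/\alpha)^{-\vartheta}$, also have infinite aperture.
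\end{example}

\subsection{An explicit estimator for meromorphic moment functions}

In the setting of Example \ref{ex-mero}, the list of classes can be replaced by linear algebra. We use a version of the robust Pad\'e approximation of \cite{GGT}. Put
\[
\phi_n(z)=\frac1n\sum_{i=1}^nX_i^{z-3}=\sum_{k\ge0}\phi_{n,k}z^k,\qquad \xi_n=\frac{\log n}{\sqrt n},
\]
and write $\|\cdot\|_2$ for the $\ell^2$-norm of Taylor coefficients.
\begin{enumerate}
\item Take the least $m\ge1$ for which there are real polynomials $P,Q$ of degree at most $m$ with $\|Q\|_2=1$ and $\|Q\phi_n-P\|_2\le2\xi_n$. For each $m$ this is a singular value problem. Since $0\le\phi_{n,k}\le3^{-k}$, we always have $m=O(\log n)$.
\item Put $z_0=\phi_{n,k}/\phi_{n,k+1}$ with $k=\lceil\log n/\log\log n\rceil$, and $\rho=(m/\log n)^{1/2}$. Choose $r\in[\rho,2\rho]$ to maximize $\prod_w\big|r-|w-z_0|\big|$, where $w$ runs over the zeros of $Q$ with $|w-z_0|\le1$.
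\item Let $N_Q$ and $S_Q$ be the number and the sum of the zeros of $Q$ in $|z-z_0|<r$, and likewise for $P$. Output $\check\alpha_n=(S_Q-S_P)/(N_Q-N_P)-3$, or $0$ if this is undefined.
\end{enumerate}

\begin{thm}[Nearly parametric rate for independent and network data]\label{thm-pade}
Let $F$ satisfy \eqref{RV}, with $M_F$ meromorphic in $\C$, and let $\eta>0$. For all large $n$, every data set with
\begin{equation}\label{input}
\max_{|z|=1}|\phi_n(z)-M_F(z-3)|\le\xi_n
\end{equation}
satisfies $|\check\alpha_n-\alpha|\le n^{-1/2+\eta}$. For independent observations, \eqref{input} holds almost surely for all large $n$. For the degree sequence of the affine preferential attachment model, with $F$ its limiting degree law, it holds with probability tending to one.
\end{thm}

The proof is in Appendix \ref{app-pade}. For these networks, the rate should be compared with $n^{-1/(\alpha+2)}$ for PLFit \cite{Wang}. The estimator $\check\alpha_n$ does not use the attachment rule.

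\subsection{Concluding comments}

The estimator $\widehat\alpha_n$ establishes what is statistically possible, and we do not know an efficient algorithm with all of its properties. The sample size from which Theorems \ref{thm-upper} and \ref{thm-pade} apply depends on $F$, and we make no claim about performance in small samples. The intervals of Corollary \ref{cor-CI} are valid for every $n$, but require the class to be specified. When $\omega(F)=\Theta(F)=0$, for instance for $L(x)=\exp(\sqrt{\log x})$, we prove only consistency. It would be interesting to find the optimal rates for such tails, and the exact lower-order factors for specific classes.

\section{Stability of the exponent: proofs}\label{sec-stab}

In this section we prove Propositions \ref{prop-pole} and \ref{prop-branch}. Constants $C$ may change between lines, but never depend on $G$ or $G'$.

We use the two-constants theorem \cite[Section 4.3]{Ransford} in the following form. Suppose that $\Psi$ is holomorphic with $|\Psi|\le A$ in a bounded domain, and that $|\Psi|\le A\eta$, with $\eta\le1$, on a relatively closed subset. If Brownian motion from $s$ reaches that subset before leaving the domain with probability $u$, then $|\Psi(s)|\le A\eta^u$. The subset may also be a boundary arc up to which $\Psi$ is continuous. The initial smallness comes from the next lemma.

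\begin{lemma}[Close distributions have close transforms]\label{lem-close}
Suppose that $\ov G(x),\ov{G'}(x)\le Kx^{-a}$ for $x\geq1$, with $K\geq 1$. Let $0<t\le1$ and $\eta=a(1-t/2)-b>0$. Then
\[
\sup_{\re s\le b}|T_G(s)-T_{G'}(s)|\le C(K,t,\eta)\,d(G,G')^t.
\]
\end{lemma}

\begin{proof}
Put $\Delta(y)=\big|\ov G(\e^y)^{1/2}-\ov{G'}(\e^y)^{1/2}\big|$. At the point $\e^y$,
\[
|\ov G-\ov{G'}|\le\Delta^t\big(\ov G^{1/2}+\ov{G'}^{1/2}\big)^{2-t}\le4K\Delta^t\e^{-a(1-t/2)y}.
\]
The supremum is therefore at most $4K\int_0^\infty\big(\Delta(y)/(1+y)\big)^t(1+y)^t\e^{-\eta y}dy$. Apply H\"older's inequality with exponents $2/t$ and $2/(2-t)$.
\end{proof}

\subsection{Stability at a pole: proof of Proposition \ref{prop-pole}}

For a domain $V$, let $u_{V,b}(s)$ be the probability that Brownian motion from $s$ reaches $\{\re s\le b\}$ before leaving $V$. This function is harmonic in $V\cap\{\re s>b\}$.

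\medskip\noindent{\bf Step 1: choice of the classes.}
Take an admissible $\Omega$ with $\omega(\Omega,\alpha)>\gamma$. For $0<b<\alpha/2$, the strong Markov property and the gambler's ruin formula give
\[
u_{\Omega,b}(\alpha)\ge\omega(\Omega,\alpha)\frac{\alpha/2}{\alpha-b}.
\]
Fix such a $b$ with $u_{\Omega,b}(\alpha)>\gamma$. A stopped Brownian path is compact. So, by exhausting $\Omega$, we find a connected finite union $V\ni\alpha$ of rational discs, with closure in $\Omega$, such that $u_{V,b}(\alpha)>\gamma$.

By Landau's theorem, $T_F$ has a pole at $\alpha$, say of order $q\ge1$. Choose a rational disc $D$ with $\alpha\in D\subseteq V$, so small that $u_{V,b}\ge\gamma$ on $D$ and that $(s-\alpha)^qT_F(s)$ is holomorphic and zero-free on the closure of $D$. Choose a rational $a\in(2b,\alpha)\cap D$. Let $m$ be the number of other poles of $T_F$ in the closure of $V$, counted with multiplicity. For $K$ large, $F$ belongs to
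\[
\cM=\cM(V,a,K,m,q)\qquad\text{and}\qquad\cM'=\cM(D,a,K,0,q).
\]
For $G\in\cM\cap\cM'$, the two meromorphic extensions of $T_G$ agree on $D$, since they agree on $D\cap\{\re s<a\}$.

\medskip\noindent{\bf Step 2: comparison on a circle.}
Let $G,G'\in\cM\cap\cM'$. Let $P_G,P_{G'},P_F$ be the polynomials in the definition of $\cM$. The function $\Psi=P_GP_{G'}(T_G-T_{G'})$ is holomorphic and bounded by $C$ on $V$. By Lemma \ref{lem-close} with $t=1$, it is bounded by $Cd(G,G')$ on $V\cap\{\re s\le b\}$. The two-constants theorem gives
\[
|\Psi|\le Cd(G,G')^\gamma\quad\text{on }D.
\]
Fix $\rho>0$, depending only on $D$ and $\alpha$, with $\{|s-\alpha|\le2\rho\}\subset D$. The three polynomials have $3(m+q)$ zeros in total. So some circle $\Gamma$, with centre $\alpha$ and radius in $[\rho,2\rho]$, stays at distance at least $\rho/(6(m+q)+2)$ from all of them. Dividing by $P_GP_{G'}$, we obtain
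\begin{equation}\label{circle}
|T_G-T_{G'}|\le Cd(G,G')^\gamma\quad\text{on }\Gamma.
\end{equation}
The same bound holds for the pairs $(G,F)$ and $(G',F)$. Since $|T_F|\ge1/C$ on $\Gamma$, we can choose $d_0$ so that, for $G,G'\in\cK$, both $T_G/T_F$ and $T_{G'}/T_F$ are within $1/4$ of $1$ on $\Gamma$.

\medskip\noindent{\bf Step 3: location of the pole.}
By the argument principle, $T_G$ has $q$ more poles than zeros inside $\Gamma$. As $G\in\cM'$, it has at most one pole $p$ in $D$, which is real and of order at most $q$. Hence $p$ lies inside $\Gamma$ and has order exactly $q$, and $T_G$ has no zeros inside $\Gamma$.

The function $T_G$ is holomorphic for $\re s<\alpha(G)$, so $a\le\alpha(G)\le p$. Thus $\alpha(G)\in D$, and Landau's theorem forces $\alpha(G)=p$. The same applies to $G'$. On $\Gamma$, the principal logarithm of $T_G/T_{G'}$ is well defined, and therefore
\[
q\big(\alpha(G')-\alpha(G)\big)=\frac1{2\pi i}\oint_\Gamma s\,d\log\frac{T_G}{T_{G'}}=-\frac1{2\pi i}\oint_\Gamma\log\frac{T_G}{T_{G'}}\,ds.
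\]
By \eqref{circle}, the last expression is at most $Cd(G,G')^\gamma$ in modulus. \qed

\subsection{Stability at a branch point: proof of Proposition \ref{prop-branch}}

Write $d=d(G,G')$, $\alpha(G)=\alpha$ and $\alpha(G')=\alpha+\delta$, where we may assume $\delta>0$. If $\delta\ge\delta_0$, then \eqref{logbounds} separates the two tails on an interval depending only on $\delta_0$ and $K$, so that $d$ is bounded away from zero. By decreasing $d_0$, we may thus assume that $\delta$ is as small as we wish.

Put $\ell_G(y)=\e^{\alpha(G)y}\,\ov G(\e^y)$, and consider
\begin{equation}\label{Psi}
\Psi(z)=T_G(\alpha-z)-T_{G'}(\alpha-z)=\int_0^\infty\big(\ell_G(y)-\e^{-\delta y}\ell_{G'}(y)\big)\e^{-zy}dy,
\end{equation}
initially for $\re z>0$. We bound $\Psi$ from above and from below at distance of order $\delta$ from the origin.

\medskip\noindent{\bf Step 1: upper bound.}
Choose $\Theta'$ with $\max(\pi/2,\pi\kappa)<\Theta'<\Theta$, and $A\ge2$ with $\arcsin(1/A)<(\Theta-\Theta')/2$. Put $r=1/(2K)$ and
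\[
W=\{A\delta\le|z|\le r,\ |\arg z|\le\Theta'/2\}.
\]
For $z\in W$, both $z$ and $z+\delta=z(1+\delta/z)$ lie in $\Sigma(\Theta,1/K)$ and have modulus at least $\delta$. Hence $\Psi$ continues to a neighbourhood of $W$, with $|\Psi|\le C\delta^{-K}$ on $W$. On the boundary arc $\{|z|=r,\ |\arg z|\le\pi/4\}$ we have $|\Psi|\le Cd^t$. This follows from Lemma \ref{lem-close} with $a=\alpha-r/4$, $b=\alpha-r/2$ and $t=r/(4K)$.

In the coordinates $x+iv=\log(z/(A\delta))$, the set $W$ is a rectangle of height $\Theta'$ and length $\Lambda=\log(r/(A\delta))$. Put $\lambda=\pi/\Theta'<2$. By separation of variables, the harmonic measure of the arc is
\[
\sum_{j\ge1,\ j\text{ odd}}\frac{4\sin(j\lambda\pi/4)}{j\pi}\,\frac{\sinh(j\lambda x)}{\sinh(j\lambda\Lambda)}\cos(j\lambda v).
\]
Let $z_0=2A\delta$ and $U=\{|z-z_0|\le z_0/4\}$. On $U$ we have $\log(3/2)\le x\le\log(5/2)$ and $|v|\le\arcsin(1/4)$. There the first term is at least $\delta^\lambda/C$, while the others sum to $O(\delta^{3\lambda})$. The two-constants theorem gives
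\begin{equation}\label{upperU}
\max_U|\Psi|\le C\delta^{-K}d^{\,\delta^\lambda/C}.
\end{equation}

\medskip\noindent{\bf Step 2: lower bound.}
Let $Y$ have the gamma distribution with shape $k+1$ and rate $z_0$. Differentiating \eqref{Psi},
\begin{equation}\label{deriv}
\frac{(-1)^kz_0^{k+1}}{k!}\Psi^{(k)}(z_0)=\E[\ell_G(Y)]-\E[\e^{-\delta Y}\ell_{G'}(Y)].
\end{equation}
By \eqref{logbounds} and Jensen's inequality, the first expectation is at least $K^{-1}(1+(k+1)/z_0)^{-K}$. The second is at most
\[
K\sup_{y\ge0}\big[(1+y)^K\e^{-\delta y/2}\big]\,\E[\e^{-\delta Y/2}]\le C\delta^{-K}\Big(1+\frac1{4A}\Big)^{-k}.
\]
Take $k=\lceil C_1\log(1/\delta)\rceil$ with $C_1$ large. For small $\delta$, the first expectation is then at least $2\delta^{2K}$ and the second is at most $\delta^{2K}$. By Cauchy's estimate, the left-hand side of \eqref{deriv} is at most $z_04^k\max_U|\Psi|$. Consequently,
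\begin{equation}\label{lowerU}
\max_U|\Psi|\ge\delta^{C}.
\end{equation}

\medskip\noindent{\bf Step 3: conclusion.}
Combining \eqref{upperU} and \eqref{lowerU} gives $\delta^\lambda|\log d|\le C\log(1/\delta)$. If $\delta>|\log d|^{-\kappa}$, this implies $|\log d|^{1-\lambda\kappa}\le C\log|\log d|$. Since $\lambda\kappa<1$, that is impossible for small $d$. \qed

\section{Proof of optimality subject to auxiliary results}\label{sec-lower}

In this section we reduce Theorem \ref{thm-lower} to two propositions, which show that the exponent can be moved without the data noticing. Their proofs are in Appendix \ref{app-pert}. We describe distributions by the density $f$ of $\log X$ on $(0,\infty)$.

\subsection{Two spaces of distributions}

Let $\Omega$ and $\sigma'$ be as in Theorem \ref{thm-lower}(a), and fix $\sigma\in(0,\sigma')$. Let $\mathcal E$ consist of the continuous real functions $r$ on $[0,\infty)$ with $\|r\|=\sup_y\e^{\sigma y}|r(y)|<\infty$, whose transform $\widehat r(s)=\int_0^\infty\e^{sy}r(y)dy$ extends holomorphically to $\Omega$. With convergence in $\|\cdot\|$ together with locally uniform convergence of $\widehat r$ on $\Omega$, this is a Fr\'echet space. Let $\cX$ be the open set of pairs $(\alpha,r)\in(0,\sigma)\times\mathcal E$ with $\|r\|<c:=\alpha(1-\widehat r(0))$. To such a pair we associate the probability density
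\[
f(y)=c\,\e^{-\alpha y}+r(y)\ge(c-\|r\|)\e^{-\alpha y}.
\]
Then $M_F(s)=c/(\alpha-s)+\widehat r(s)$, so $\Omega$ is admissible for $F$.

For $\Theta>\pi$, put $\theta=(\Theta-\pi)/2$. Let $\mathcal H$ be the Banach space, under the supremum norm, of bounded holomorphic functions $g$ on $\Sigma(2\theta,\infty)$ that are real on $(0,\infty)$ and tend to $0$ as $y\to+\infty$. To $(\alpha,g)\in\cY=(0,\infty)\times\mathcal H$ we associate the density proportional to $\exp(-\alpha y+g(y))$. It satisfies \eqref{logbounds}. Rotating the ray of integration in $M_F$, as in Example \ref{ex-horror}, shows that $\Theta(F)\ge\Theta$.

Both $\cX$ and $\cY$ are Baire spaces that contain Pareto laws. In both, $\ov F(x)$ is asymptotic to a multiple of $x^{-\alpha}$, and $F$ depends continuously on the parameter in total variation. We call a sequence $(G_n)$ \emph{indistinguishable from} $F$ when the total variation distance between $G_n^{\otimes n}$ and $F^{\otimes n}$ tends to zero.

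\begin{propn}[Moving a pole]\label{prop-move1}
For every $F\in\cX$ and every neighbourhood $\cN$ of $F$, there is a $\gamma\in(0,\omega(\Omega,\alpha))$ with the following property. For all positive $\delta_n=O(n^{-\gamma/2})$, there are $G_n\in\cN$, defined for large $n$ and indistinguishable from $F$, with $\alpha(G_n)=\alpha+\delta_n$.
\end{propn}

\begin{propn}[Moving a branch point]\label{prop-move2}
For every $F\in\cY$ and all positive $\delta_n=o((\log n)^{-\Theta/\pi})$, there are $G_n\to F$ in $\cY$, indistinguishable from $F$, with $\alpha(G_n)=\alpha+\delta_n$.
\end{propn}

\subsection{Optimality: proof of Theorem \ref{thm-lower}}

We first check that $\alpha\mapsto\omega(\Omega,\alpha)=u_{\Omega,\alpha/2}(\alpha)$ is continuous on $(0,\sigma)$. Indeed, $u_{\Omega,b}$ is harmonic, and for $b<b'<\sigma$ and $\re s\ge b'$, gambler's ruin gives
\[
\frac{\sigma-b'}{\sigma-b}\,u_{\Omega,b'}(s)\le u_{\Omega,b}(s)\le u_{\Omega,b'}(s).
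\]
Put $\psi_n(G)=b_nn^{-\omega(\Omega,\alpha(G))/2}$ on $\cX$, and $\psi_n(G)=b_n(\log n)^{-\Theta/\pi}$ on $\cY$. In either space, for integers $j,N\ge1$, the set
\[
\mathcal Z_{j,N}=\big\{G\colon\prob_G\big(|\widetilde\alpha_n-\alpha(G)|\le\psi_n(G)\big)\ge1/j\text{ for all }n\ge N\big\}
\]
is closed, because each probability is upper semicontinuous in $G$.

Suppose that $\mathcal Z_{j,N}$ contains a neighbourhood $\cN$ of some $F$. For $i=1,\dots,j$, apply Proposition \ref{prop-move1} with $\delta_n=3in^{-\gamma/2}$, or Proposition \ref{prop-move2} with $\delta_n=3i\psi_n$. Together with $F$, this gives $j+1$ members $G$ of $\cN$. For large $n$, the intervals $[\alpha(G)-\psi_n(G),\alpha(G)+\psi_n(G)]$ are disjoint. In $\cX$ this uses that $\psi_n(G)\le n^{-\gamma/2}$ for large $n$, by $\gamma<\omega(\Omega,\alpha(F))$ and continuity. By indistinguishability, $\widetilde\alpha_n$ falls in each interval with $\prob_F$-probability at least $1/j-o(1)$. These probabilities eventually sum to more than one, a contradiction.

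Thus $\bigcup_{j,N}\mathcal Z_{j,N}$ is meagre, and every $F$ outside it satisfies
\[
\liminf_{n\to\infty}\prob_F(|\widetilde\alpha_n-\alpha|\le\psi_n(F))=0.
\]
Finally, apply this conclusion to $\widehat\alpha_n$, with $b_n=1/\log\log n$. By Theorem \ref{thm-upper}, the sets $\{F\in\cX\colon\omega(F)>\omega(\Omega,\alpha)\}$ and $\{F\in\cY\colon\Theta(F)>\Theta\}$ are meagre as well. Baire's theorem completes the proof. \qed

\begin{remark}[Local minimax rates]
Let $F\in\cX$ and $\gamma<\omega(\Omega,\alpha)$. If the proof of Proposition \ref{prop-pole} is run with this $\Omega$ and a large $K$, then $\cK$ contains a neighbourhood of $F$ in $\cX$. Likewise, for $\Theta'<\Theta$, every point of $\cY$ has a neighbourhood inside some $\cS(\Theta',K)$. Corollary \ref{cor-CI} and Propositions \ref{prop-move1}--\ref{prop-move2} therefore show that $\omega(\Omega,\alpha)/2$ and $\Theta/\pi$ are also the local minimax exponents at every point of these spaces.
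\end{remark}

\appendix

\section{Proof of Proposition \ref{prop-inherit}}\label{app-inherit}

\noindent{\bf Step 1: concentration.}
Fix $x$. The binomial Chernoff bound, together with the fact that relative entropy dominates the squared Hellinger distance, shows that $Z_x=n(\ov F_n(x)^{1/2}-\ov F(x)^{1/2})^2$ satisfies $\prob(Z_x\ge u)\le2\e^{-u}$. Hence $\E[\e^{Z_x/2}]\le3$. As $(1+y)^{-2}dy$ is a probability measure, Jensen's inequality gives $\E[\exp(nd(F_n,F)^2/2)]\le3$. Now \eqref{conc} follows from Markov's inequality. By the Borel--Cantelli lemma, almost surely $F\in\cB_0$ for all large $n$, and then $d(\widehat F_n,F)<2\vep_n$.

\medskip\noindent{\bf Step 2: the listed classes are closed.}
Let $d(G_k,G)\to0$, with all $G_k$ in one class. Along a subsequence, $\ov G_k\to\ov G$ almost everywhere. By right-continuity, tail bounds pass to the limit, which settles $\mathcal R(a,b,K)$.

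For $\cM(V,a,K,m,q)$, dominated convergence gives $T_{G_k}\to T_G$ on $\{\re s<a\}$. Along a further subsequence, the zeros of the polynomials $P_k$ converge, and by Montel's theorem so do the extensions of $P_kT_{G_k}$ to $V$. The limits show that $G$ is in the class.

For $\cS(\Theta,K)$, pass to a subsequence with $\alpha(G_k)\to\alpha'$. Then $G$ satisfies the bounds in \eqref{logbounds} with exponent $\alpha'$, so $\alpha(G)=\alpha'$. Dominated convergence gives $T_{G_k}(\alpha(G_k)-z)\to T_G(\alpha'-z)$ for $z>0$, and Montel's theorem provides the continuation with the required bound.

\medskip\noindent{\bf Step 3: inheritance.}
Let $F\in\cC_j$. By Step 2, for large $n$ every $\cC_i$ with $i\le j$ and $F\notin\cC_i$ is at distance more than $2\vep_n$ from $F$. If also $F\in\cB_0$, these classes miss $\cB_0$ and are skipped. By induction on $i\le j$, we have $F\in\cB_i$, and each $\cC_i$ that contains $F$ is kept. Hence $\widehat F_n\in\cB_n\subseteq\cB_j\subseteq\cC_j$ for large $n$. \qed

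\section{Proofs of the auxiliary results in Section \ref{sec-lower}}\label{app-pert}

\subsection{Proof of Proposition \ref{prop-move1}}

Write $F=(\alpha,r)$, $\omega=\omega(\Omega,\alpha)>0$ and $S=\C\setminus\Omega$. There is a compact $E\subset\Omega$ such that $\cN$ contains all $(\alpha',r')$ for which $|\alpha'-\alpha|$, $\|r'-r\|$ and $\sup_E|\widehat{r'}-\widehat r|$ are small enough. We may assume that $E$ contains a closed disc centred at $\alpha$. Put $E'=E\cup\{\re s=\sigma\}$.

\medskip\noindent{\bf Step 1: choice of the exponent.}
For closed $J\subseteq S$, let $h_J(s)$ be the probability that Brownian motion from $s$ hits $J$ before $\{\re s\le\alpha/2\}$. Then $h_S(\alpha)=1-\omega$. There is a $u_0>0$ with $h_S\le1-u_0$ on $E'$. On $E$ this follows from connectedness of $\Omega$ and compactness, and on the line from gambler's ruin, since $\sigma<\sigma'$. Let $R=\max_{E'}\re s$, and put
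\[
\tau=\min\{u_0/(2R),\,\omega/\alpha\},\qquad\gamma=\omega-\tau\alpha/3.
\]
Choose a symmetric compact $J\subseteq S$, possibly empty, with $h_J(\alpha)>1-\omega-\tau\alpha/3$. Then
\begin{equation}\label{margin}
\gamma+\tau\alpha+h_J(\alpha)>1+\tau\alpha/3.
\end{equation}

\medskip\noindent{\bf Step 2: a nearly extremal function.}
Write $z^*=\alpha-\bar z$. The Green function of the half-plane $\{\re s>\alpha/2\}$ is $\log|(s-z^*)/(s-z)|$. The hitting probability of a compact set is the Green potential of its equilibrium measure \cite[Chapter 6]{PS}. That is, there is a finite measure $\mu$ on $J$ with
\[
h_J(s)=\int\log\Big|\frac{s-z^*}{s-z}\Big|\,\mu(dz)\qquad(\re s\ge\alpha/2,\ s\notin J),
\]
and we may take $\mu$ symmetric. Choose finite multisets $Z_n\subseteq J$, made of conjugate pairs, whose counting measures divided by $\log n$ converge weakly to $\mu/2$. Define
\[
B_n(s)=n^{\tau(s-\alpha/2)}\prod_{z\in Z_n}\frac{s-z^*}{s-z}.
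\]
This function is holomorphic on $\Omega$, positive on $(0,\sigma)$, and bounded by $1$ for $\re s\le\alpha/2$. For $s\in E'$ with $\re s\ge\alpha/2$, the integrands above are uniformly bounded and equicontinuous on $J$. So, uniformly in such $s$,
\[
\frac{\log|B_n(s)|}{\log n}\to\tau(\re s-\alpha/2)+\tfrac12h_J(s).
\]
The limit is at most $\tau R+(1-u_0)/2\le1/2$. Therefore
\begin{equation}\label{Bn}
B_n(\alpha)=n^{(\tau\alpha+h_J(\alpha))/2+o(1)},\qquad\sup_{E'}|B_n|\le n^{1/2+o(1)}.
\end{equation}

\medskip\noindent{\bf Step 3: the perturbation.}
Let $\alpha_n=\alpha+\delta_n$, and define
\[
\Phi_n(s)=\eta_n\frac{(\e^s-1)B_n(s)}{(\alpha-s)(\alpha_n-s)},\qquad\eta_n=-\frac{c\,\delta_n}{(\e^\alpha-1)B_n(\alpha)}.
\]
By \eqref{margin} and \eqref{Bn},
\begin{equation}\label{etan}
\eta_n=O(n^{-1/2-\tau\alpha/6}),\qquad\sup_{E'}|\eta_nB_n|\to0.
\end{equation}
The principal parts of $\Phi_n$ at its two poles in $\Omega$ are $-c/(\alpha-s)$ and $c_n/(\alpha_n-s)$, where
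\[
c_n=c\,\frac{(\e^{\alpha_n}-1)B_n(\alpha_n)}{(\e^\alpha-1)B_n(\alpha)}.
\]
Since $B_n'/B_n=O(\log n)$ near $\alpha$, we have $c_n\to c$.

For fixed $n$, $\Phi_n(s)=O(|s|^{-2})$ as $|s|\to\infty$ in $\{\re s\le\sigma\}$. Hence
\[
\varphi_n(y)=\frac1{2\pi i}\int_{\re s=0}\Phi_n(s)\e^{-sy}ds
\]
is continuous and real. It vanishes for $y\le0$, as we see by moving the contour to the left. Moving it to $\re s=\sigma$ instead gives, for $y\ge0$,
\[
\varphi_n(y)=c_n\e^{-\alpha_ny}-c\,\e^{-\alpha y}+r_n(y),\qquad\|r_n\|\le\frac1{2\pi}\int_{\re s=\sigma}|\Phi_n|\,|ds|\to0,
\]
by \eqref{etan}. By Fourier inversion, $\widehat\varphi_n=\Phi_n$. Thus
\[
\widehat r_n(s)=\Phi_n(s)-\frac{c_n}{\alpha_n-s}+\frac c{\alpha-s}
\]
is holomorphic on $\Omega$. It tends to zero uniformly on $E$: outside the open disc around $\alpha$ by \eqref{etan}, and inside by the maximum principle. Also $\int\varphi_n=\Phi_n(0)=0$. It follows that, for large $n$, $f+\varphi_n$ is the density associated with $G_n=(\alpha_n,r+r_n)\in\cN$.

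\medskip\noindent{\bf Step 4: indistinguishability.}
By the lower bound on $f$, Plancherel's theorem and \eqref{etan},
\[
\chi^2(G_n,F)=\int_0^\infty\frac{\varphi_n^2}{f}\le C\int_0^\infty\varphi_n(y)^2\e^{\alpha y}dy=\frac C{2\pi}\int_{\re s=\alpha/2}|\Phi_n|^2\,|ds|\le C\eta_n^2=o(1/n).
\]
Hence $\chi^2(G_n^{\otimes n},F^{\otimes n})=(1+\chi^2(G_n,F))^n-1\to0$. \qed

\subsection{Proof of Proposition \ref{prop-move2}}

Write $F=(\alpha,g)$. Put $p=\pi/(2\theta)$, so that $1+1/p=\Theta/\pi$, and fix an integer $m>1/p$. Let $k=\lceil2\log_2n\rceil$ and $y_n=(3/\alpha)\log n$. On $\Sigma(2\theta,\infty)$, define
\[
\zeta=\tfrac12(y/y_n)^p,\qquad\chi_n(y)=\Big(1-\Big(\frac\zeta{1+\zeta}\Big)^k\Big)^m.
\]
Since $\re\zeta>0$, the number $v=\zeta/(1+\zeta)$ satisfies $|v|<1$ and $|1-v|\le1/|\zeta|$. Hence $|\chi_n|\le\min(2,k/|\zeta|)^m$. As $mp>1$, the function $y\chi_n(y)$ belongs to $\mathcal H$, with norm at most
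\[
2^my_nk^{1/p}=O((\log n)^{\Theta/\pi}).
\]
Therefore $G_n=(\alpha+\delta_n,\ g+\delta_ny\chi_n)$ converges to $F$ in $\cY$.

The density of $G_n$ is proportional to $f(y)\exp(-\delta_ny(1-\chi_n(y)))$. On $(0,\infty)$ we have $0\le1-\chi_n\le1$, and on $(0,y_n]$ we have $1-\chi_n\le m2^{-k}\le mn^{-2}$. The total variation distance between $G_n$ and $F$ is thus at most a constant times
\[
\int_0^\infty y(1-\chi_n(y))f(y)\,dy\le Cn^{-2}+C\int_{y_n}^\infty y\e^{-\alpha y}dy=O(n^{-2}).
\]
For samples of size $n$, the distance is $O(1/n)$. \qed

\section{The explicit estimator: proof of Theorem \ref{thm-pade}}\label{app-pade}

The argument is a version, for noisy data, of the convergence in capacity of Pad\'e approximants \cite{Pommerenke}. Write $\phi(z)=M_F(z-3)=\sum_k\phi_kz^k$ and $z_*=\alpha+3$, and let $q$ be the order of the pole at $z_*$. All estimates are uniform over data satisfying \eqref{input}.

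\medskip\noindent{\bf Step 1: the degree and the centre.}
Take $R>z_*$ with no pole of $\phi$ on $|z|=R$. Let $Q_R$ be a real polynomial with $\|Q_R\|_2=1$, whose zeros are the poles of $\phi$ in $|z|<R$ with their multiplicities. The Taylor polynomial of degree $j$ of $Q_R\phi$ is within $\xi_n+C_RR^{-j}$ of $Q_R\phi_n$ in $\|\cdot\|_2$. Hence $\limsup_n m/\log n\le1/(2\log R)$. Letting $R\to\infty$ gives $m=o(\log n)$, so $\rho\to0$.

The only pole of $\phi$ in $|z|\le z_*$ is $z_*$. So $z_*^k\phi_k$ is a polynomial in $k$ of degree $q-1$, up to an exponentially small error, and $\phi_k/\phi_{k+1}=z_*+O(1/k)$. For our choice of $k$, we have $z_*^k=n^{o(1)}$ and $|\phi_{n,j}-\phi_j|\le\xi_n$ for all $j$. Thus $z_0=z_*+O(\log\log n/\log n)=z_*+o(\rho)$.

\medskip\noindent{\bf Step 2: extrapolation.}
Fix $t\in(0,1)$, and take $R$ as above with $R^t>z_*+2$. The function $\Psi=Q_R(Q\phi-P)$ is holomorphic for $|z|\le R$. Since $\|Q\phi-P\|_2\le3\xi_n$, its Taylor coefficients satisfy $|\Psi_j|\le C_R\xi_n$. Since $\|P\|_2\le1+2\xi_n$, we also have $|\Psi|\le C_R\sqrt{m+1}\,R^m=n^{o(1)}$ on $|z|=R$, so $|\Psi_j|\le n^{o(1)}R^{-j}$. Taking the geometric mean of these bounds with weights $1-t$ and $t$, and summing over $j$,
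\begin{equation}\label{extrap}
|\Psi(z)|\le n^{-(1-t)/2+o(1)}\qquad(|z|\le z_*+1).
\end{equation}

\medskip\noindent{\bf Step 3: division by $Q$.}
As $\|Q\|_2=1$, we have $|Q(z)|\ge\prod_w|z-w|/(1+|w|)$, where $w$ runs over all zeros of $Q$. On the circle $\Gamma=\{|z-z_0|=r\}$, each zero with $|w-z_0|>1$ contributes at least $1/C$. For the other zeros, $1+|w|\le C$ and $|z-w|\ge\big|r-|w-z_0|\big|$. By Chebyshev's theorem, a monic polynomial of degree $j$ has maximum modulus at least $(\rho/4)^j$ on $[\rho,2\rho]$. Our choice of $r$ therefore gives
\[
|Q|\ge(\rho/C)^m=\exp\big(-\rho^2\log(C/\rho)\log n\big)=n^{-o(1)}\quad\text{on }\Gamma.
\]
Moreover, $|Q_R\phi|\ge1/C_R$ near $z_*$. By \eqref{extrap},
\[
\Big|\frac P{Q\phi}-1\Big|\le n^{-(1-t)/2+o(1)}\quad\text{on }\Gamma.
\]
For large $n$, the function $\phi$ has no zeros inside $\Gamma$, and its only pole there is $z_*$. As in the proof of Proposition \ref{prop-pole}, the argument principle gives $N_Q-N_P=q$ and $|S_Q-S_P-qz_*|\le n^{-(1-t)/2+o(1)}$. Since $t$ is arbitrary, the first claim follows.

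\medskip\noindent{\bf Step 4: verification of \eqref{input}.}
For $|z|=1$, the point $s=z-3$ has $\re s\le-2$ and $|s|\le4$. Integration by parts gives $|\phi_n(z)-\phi(z)|\le2\sup_x|F_n(x)-F(x)|$. For independent data, \eqref{input} then follows from the Dvoretzky--Kiefer--Wolfowitz inequality and the Borel--Cantelli lemma.

For preferential attachment, let $P_k(n)$ be the proportion of vertices of degree $k$, and $p_k$ its limit. By \cite[Theorem 8.3]{Hofstad}, there is a $C$ such that $\max_k|P_k(n)-p_k|\le C\sqrt{\log n/n}$ with probability tending to one. On this event, $|\phi_n(z)-\phi(z)|\le C\sqrt{\log n/n}\sum_kk^{-2}\le\xi_n$ for large $n$. \qed

\end{document}
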